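\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}[section]
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\fvs}{\mathsf{fvs}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\collapse}{\ensuremath{\mathsf{NP}\subseteq\mathsf{coNP}/\mathsf{poly}}}
\newcommand{\CC}{\textsc{Correlation Clustering}}
\newcommand{\EM}{\textsc{Edge Multicut}}
\newcommand{\VM}{\textsc{Vertex Multicut}}
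\newcommand{\defproblem}[3]{\begin{tcolorbox}[colback=white,colframe=black!25]
#1\\[2pt]\emph{Input:} #2\\ \emph{Task:} #3\end{tcolorbox}}

\title{Lossy Kernelization of Correlation Clustering and Multicut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider correlation clustering on general graphs and the edge and vertex multicut problems, parameterized by the cost of a solution. Under standard assumptions, these problems have neither polynomial kernels nor constant-factor approximations. We prove that each of them has a randomized $2$-approximate kernel of polynomial size. Some constant loss is necessary: the ratio cannot be $1.108$ unless $\collapse$, and it cannot be below $3/2$ if the Unique Games Conjecture also holds. Our main tool is a set of $\Oh(|S||T|)$ vertices that contains all closest minimum cuts between subsets of $S$ and $T$ in an arbitrary digraph. This improves the cubic cut-covering lemma of Kratsch and Wahlstr\"om to the optimal quadratic bound.
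\end{abstract}

\section{Introduction}\label{sec:intro}

A polynomial \emph{kernel} shrinks an instance of a parameterized problem, in polynomial time, to an equivalent instance whose size is polynomial in the parameter~\cite{FLSZ}. For many optimization problems this is too much to ask. \emph{Lossy kernelization}, due to Lokshtanov, Panolan, Ramanujan, and Saurabh~\cite{LPRS}, allows the preprocessing to lose a factor $\alpha$. It only requires that a $c$-approximate solution of the small instance can be converted into an $\alpha c$-approximate solution of the input. An exact kernel and an $\alpha$-approximation algorithm each give such a reduction, so the notion is most informative when neither is available.

Bandyapadhyay, Fomin, Golovach, Purohit, and Simonov~\cite{BFGPS} asked what this framework can contribute to clustering. They studied $k$-median with clusters of equal size, parameterized by the cost. They gave a $2$-approximate polynomial kernel and showed that an exact polynomial kernel and a PTAS are both unlikely. Their work suggests a more demanding test.

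\begin{tcolorbox}[colback=green!5!white,colframe=blue!40!black]
Can a lossy kernel achieve a constant ratio for a clustering problem that has no polynomial kernel and no constant-factor approximation at all?
\end{tcolorbox}

The natural candidate is correlation clustering~\cite{BBC} in its general form. Some pairs of objects are known to be similar, some are known to be dissimilar, and nothing is known about the other pairs.

\defproblem{\CC}{A multigraph in which every edge is either \emph{positive} or \emph{negative}.}{Partition the vertices into clusters, minimizing the number of \emph{disagreements}: positive edges between clusters and negative edges inside clusters.}

Parallel edges model integer weights, and we allow loops. Both can be removed by subdividing edges. The problem is known to be equivalent to the edge version of the following separation problem~\cite{CGW,DEFI}.

\defproblem{\EM{} (respectively, \VM)}{An undirected graph $G$ and a family $\cP$ of pairs of vertices, called \emph{requests}.}{Find a \emph{multicut} of minimum size, that is, a set $Z$ of edges (respectively, vertices) such that no component of $G-Z$ contains both ends of a request.}

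In the vertex version, the ends of a request may be deleted and may coincide. As in~\cite{BFGPS}, the parameter is a budget $B$ for the cost, and all solutions that cost more than $B$ are given the value $B+1$. None of the three problems has a polynomial kernel unless $\collapse$~\cite{CKPPW}. Under the Unique Games Conjecture (UGC)~\cite{Khot}, none has a constant-factor approximation~\cite{CKKRS}. Our main result answers the question for all three.

\begin{theorem}\label{thm:kernel}
\CC, \EM, and \VM{} parameterized by $B$ admit randomized $2$-approximate kernels of polynomial size. The output graph has $\Oh(B^3\log^3B)$ vertices for the first two problems and $\Oh(B^9\log^6B)$ vertices for the third.
\end{theorem}

The bounds do not depend on the number of requests or clusters. The algorithm finds a small set of edges or vertices that contains a $2$-approximate solution and makes everything else undeletable, so lifting a solution loses nothing. We are not aware of any earlier polynomial-size approximate kernel with a constant ratio for these problems.

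Our second result shows that the ratio cannot approach $1$. In particular, there is no polynomial size approximate kernelization scheme (PSAKS).

\begin{theorem}\label{thm:lower}
Unless $\collapse$, none of the three problems parameterized by $B$ has an $\alpha$-approximate polynomial kernel for $\alpha<3/(2+1/\sqrt2)\approx1.1082$. Assuming also UGC, the same holds for every $\alpha<3/2$.
\end{theorem}

Theorem~\ref{thm:lower} applies to randomized kernels as defined in Section~\ref{sec:prelim}. We do not close the gap between $3/2$ and $2$.

The proof of Theorem~\ref{thm:kernel} needs a stronger form of a basic tool of kernelization. The \emph{cut-covering lemma} of Kratsch and Wahlstr\"om~\cite{KW} takes a digraph with terminal sets $S$ and $T$. It finds $\Oh(|S||T|\min\{|S|,|T|\})$ vertices that include \emph{some} minimum $(S',T')$-vertex cut for all $S'\subseteq S$ and $T'\subseteq T$. We need the particular minimum cut that is \emph{closest} to $S'$. We obtain it, and with fewer vertices.

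\begin{theorem}\label{thm:cover}
There is a randomized polynomial time algorithm that, given a digraph $G$ and $S,T\subseteq V(G)$, computes a set $M\supseteq S$ of at most $|S|(|T|+1)$ vertices. With high probability, $M$ contains the closest minimum $(S',T')$-cut for all $S'\subseteq S$ and $T'\subseteq T$.
\end{theorem}

By bypassing the vertices outside $M\cup T$, we see that every digraph with $k$ terminals has an exact vertex-cut sparsifier on $\Oh(k^2)$ vertices. He, Li, and Wahlstr\"om~\cite{HLW} proved this for acyclic digraphs, also covering the closest cuts, and showed that $\Omega(k^2)$ vertices are necessary. To our knowledge, the best previous bound for general digraphs was $\Oh(k^3)$.

\medskip\noindent\textbf{Related work.}
On complete unweighted graphs, \CC{} is \textsc{Cluster Editing}. This case has constant-factor approximations~\cite{BBC,CGW} and a kernel with $2B$ vertices~\cite{ChenMeng}. On general graphs, polynomial time algorithms achieve a logarithmic ratio~\cite{GVY96,CGW,DEFI}. The three problems are fixed-parameter tractable~\cite{BDT,MR14}, and faster parameterized $2$-approximations were given in~\cite{MR09,LMRSZ}. Polynomial kernels are known for \EM{} on trees~\cite{BDTY}. They are also known for \CC{} when $B$ is combined with a parameter of the graph of undecided pairs; see Bodlaender et al.~\cite{BFHMPR} and the recent work of Garvardt and Komusiewicz~\cite{GK}. When the number of requests is a second parameter, \EM{} has the kernels of~\cite{KW} and the quasipolynomial kernel of Wahlstr\"om~\cite{Wahlstrom}.

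\medskip\noindent\textbf{Our approach.}
We start from an approximate multicut $X$ of size $\Oh(B\log B)$. Only the components of an optimal solution that meet $X$ matter. For edge deletion, we can separate each of them from the rest of the graph independently, paying for every edge at most twice. This is the source of the factor $2$, as in the parameterized approximation of Marx and Razgon~\cite{MR09}. Each separation can then be pushed towards $X$ until it is closest. For closest cuts, a few requests represent all the others. This idea comes from the kernel for \textsc{Digraph Pair Cut} in~\cite{KW}.

Two difficulties remain. First, we cannot simply discard the other requests, because repairing the solution afterwards would lose a factor $2$ again. We keep them all and mark the closest cuts themselves, using Theorem~\ref{thm:cover}. The proof of that theorem in~\cite{HLW} for acyclic digraphs uses a topological order to obtain a triangular matrix. In place of an order, we use the walk-generating function $(I-zW)^{-1}$, which is the identity matrix at $z=0$ whether or not there are cycles.

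Second, one deleted \emph{vertex} can border many components, so separating them independently is too expensive. We show that the shared vertices that matter lie in a small set that can be computed. For this we give each component its own line in a two-dimensional vector space. This device is borrowed from Schrijver's reduction of Mader's path packing to linear matroid parity~\cite[Chapter~73]{Schrijver}. The associated cost function is modeled on the half-integral relaxation of vertex multiway cut~\cite{GVY04}.

All our linear algebra is expressed through solutions of a random linear system on the graph. This is the classical representation of gammoids~\cite{Mason}, also familiar from network coding~\cite{CLL}.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation and gives two standard lemmata. Theorems~\ref{thm:cover} and~\ref{thm:kernel} are proved in Section~\ref{sec:kernel}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Open problems are listed in Section~\ref{sec:concl}.

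\section{Preliminaries}\label{sec:prelim}

\paragraph{Lossy kernel.}
We follow~\cite{LPRS}. Let $\opt(I)$ be the minimum cost of a solution of an instance $I$. In the parameterized instance $(I,B)$, a feasible solution $\sigma$ of cost $c$ has the value $\val(\sigma)=\min\{c,B+1\}$, and $\Opt(I,B)=\min\{\opt(I),B+1\}$. An \emph{$\alpha$-approximate polynomial kernel} consists of two polynomial time algorithms. The \emph{reduction algorithm} maps $(I,B)$ to an instance $(I',B')$ of size $B^{\Oh(1)}$. The \emph{lifting algorithm} receives both instances and a solution $\sigma'$ of $(I',B')$, and returns a solution $\sigma$ of $(I,B)$ with
\begin{equation}\label{eq:lossy}
\frac{\val(\sigma)}{\Opt(I,B)}\le\alpha\cdot\frac{\val(\sigma')}{\Opt(I',B')},
\end{equation}
where $0/0=1$. In a \emph{randomized} kernel, the two algorithms share random bits. The size bound must always hold, and with probability greater than $1-2^{-N}$ inequality~(\ref{eq:lossy}) must hold for all $\sigma'$. Here $N$ is the bit length of $(I,B)$.

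\begin{observation}\label{obs:lossy}
Inequality~(\ref{eq:lossy}) can be achieved with $\alpha=2$ and $B'=2B$ if the following hold.
\begin{itemize}
\item[(i)] If $\opt(I)\le B$, then $\opt(I')\le2\,\opt(I)$.
\item[(ii)] Every solution of $I'$ of cost at most $2B$ can be turned in polynomial time into a solution of $I$ of no greater cost.
\end{itemize}
\end{observation}

Indeed, (i) gives $\Opt(I',2B)\le2\,\Opt(I,B)$. If we lift solutions of larger cost to an arbitrary feasible solution, then (ii) gives $\val(\sigma)\le\val(\sigma')$ in all cases. When the reduction algorithm finds that $\opt(I)>B$, every feasible solution has the optimal value and a trivial instance can be returned. We then say that the algorithm \emph{rejects}.

\paragraph{Graphs and cuts.}
For a set $A$ of vertices of a digraph, $N^+(A)$ is the set of out-neighbors of $A$ outside $A$. An undirected graph is treated as a digraph with two opposite arcs for each edge, and then we write $N(A)$. For a set $S$ of vertices, let
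\[
\partial_SA=(S\cup N^+(A))\setminus A .
\]
An \emph{$(S,T)$-cut} is a vertex set that meets every path from $S$ to $T$. It may intersect $S$ and $T$. If $D\cap T=\emptyset$, then $\partial_SD$ is an $(S,T)$-cut. Conversely, if $C$ is an $(S,T)$-cut and $D$ is the set of vertices reachable from $S\setminus C$ in $G-C$, then $D\cap T=\emptyset$ and $\partial_SD\subseteq C$. Among the sets $D$ disjoint from $T$ that minimize $|\partial_SD|$, take an inclusion-minimal one. It is well known to be unique, and $\partial_SD$ is the \emph{closest minimum $(S,T)$-cut}. We call $D$ its \emph{source side}.

We say that a set \emph{contains} a request if it contains both of its ends. Unless stated otherwise, a multicut is a set of vertices. The next lemma eliminates undeletable vertices.

\begin{lemma}\label{lem:torso}
Let $U$ be a multicut of $(G,\cP)$. One can compute in polynomial time an instance $(G_U,\cP_U)$ with vertex set $U$ whose multicuts are exactly the multicuts of $(G,\cP)$ contained in $U$. The graph $G_U$ is obtained from $G[U]$ by making $N(K)$ a clique for every component $K$ of $G-U$.
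\end{lemma}

\begin{proof}
Put $\Pi(v)=\{v\}$ for $v\in U$, and $\Pi(v)=N(K)$ if $v$ lies in the component $K$ of $G-U$. Let $\cP_U$ consist of all pairs $\{s',t'\}$ with $s'\in\Pi(s)$ and $t'\in\Pi(t)$ for some $\{s,t\}\in\cP$. Let $Z\subseteq U$. Two vertices of $U\setminus Z$ are connected in $G-Z$ if and only if they are connected in $G_U-Z$. A path in $G-Z$ between the ends of $\{s,t\}\in\cP$ meets $U$, and its first and last vertices in $U$ form a request of $\cP_U$. Conversely, $s$ is connected in $G-Z$ to every vertex of $\Pi(s)\setminus Z$, and similarly for $t$.
\end{proof}

We also need an approximation whose ratio depends only on $B$. The proof is the region growing of~\cite{GVY96}.

\begin{lemma}\label{lem:approx}
Given $(G,\cP)$ and $B\ge1$, in polynomial time one can either conclude that there is no multicut of size at most $B$, or find a multicut of size at most $4B\ln(4B)$.
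\end{lemma}

\begin{proof}
Minimize $\sum_vx_v$ over $x\ge0$, subject to every path between the ends of a request having $x$-weight at least $1$, ends included. This linear program is solvable in polynomial time. If its value exceeds $B$, there is no multicut of size at most $B$.

Otherwise, start with $H=G$. While some request $\{s,t\}$ is connected in $H$, let $d(v)$ be the minimum weight of an $s$--$v$ path in $H$, and define
\[
K_\rho=\{v: d(v)<\rho\},\qquad C_\rho=\{v: d(v)-x_v<\rho\le d(v)\},\qquad \nu(\rho)=\int_0^\rho|C_r|\,dr .
\]
Then $N_H(K_\rho)\subseteq C_\rho$ and $\nu(\rho)\le x(K_\rho\cup C_\rho)\le B$. Since $d(t)\ge1$, the set $C_\rho$ is nonempty for $0<\rho\le1$, and hence $\nu(1/4)\ge1/4$. Therefore $\int_{1/4}^{1/2}|C_\rho|/\nu(\rho)\,d\rho\le\ln(4B)$. So some $\rho\in[1/4,1/2]$ satisfies $|C_\rho|\le4\ln(4B)\,\nu(\rho)$, and we can find it by trying $1/2$ and the breakpoints of $|C_\rho|$. Any two vertices of $K_\rho$ are joined by a path of weight less than $1$, so $K_\rho$ contains no request. We add $C_\rho$ to the solution and delete $K_\rho\cup C_\rho$ from $H$. The deleted sets are disjoint, which gives the size bound.
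\end{proof}

\section{Lossy Kernel}\label{sec:kernel}

Subsection~\ref{sec:tech} develops the algebraic tools and Subsection~\ref{sec:cover} proves Theorem~\ref{thm:cover}. In Subsection~\ref{sec:mark} we find a small set that contains a $2$-approximate multicut. In Subsection~\ref{sec:proof} we turn this set into a kernel.

\subsection{Technical lemmata}\label{sec:tech}

Let $G=(V,E)$ be a digraph without loops on $n$ vertices. Let $\F$ be the field with $q=2^m\ge n$ elements. Every arc $(u,v)$ receives an independent uniformly random weight $w_{uv}\in\F$. The matrix $W$ has the entries $w_{uv}$ on the arcs and zeros elsewhere. An event holds \emph{with high probability} if it fails with probability at most $2^{\Oh(n)}/q$. By taking $m$ to be a sufficiently large polynomial in the input length $N$, we can make the total failure probability of our algorithms less than $2^{-N}$.

For $S\subseteq V$, let $\cH_S$ be the vector space of the functions $h\colon V\to\F$ such that
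\begin{equation}\label{eq:harm}
h(v)=\sum_{u:\,(u,v)\in E}w_{uv}\,h(u)\qquad\text{for all }v\in V\setminus S .
\end{equation}
Note that $\cH_{S'}\subseteq\cH_S$ if $S'\subseteq S$. The determinant of the submatrix of $I-W$ on $V\setminus S$ is a polynomial in the weights with constant term $1$. By the Schwartz--Zippel lemma it is nonzero with high probability, and then $\dim\cH_S=|S|$. Whenever an algorithm below computes a basis of some $\cH_S$ and finds that the dimension is larger, it stops and returns $S$. Thus our size bounds always hold.

A \emph{labeled set} is a set $A\subseteq V$ together with a map $\lambda\colon A\to\F$ such that $\lambda(u)=\lambda(v)$ for every arc $(u,v)$ inside $A$. Subsets of $A$ inherit the labels. For $v\notin A$, let $r_A(v)$ be the number of distinct labels on the in-neighbors of $v$ in $A$, or $2$ if this number exceeds $2$. Define
\[
\cost_S(A)=|S\setminus A|+\sum_{v\notin A\cup S}r_A(v).
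\]
We say that $A$ is \emph{$S$-closest} if $\cost_S(A')>\cost_S(A)$ for every proper subset $A'$ of $A$.

A set for which no labels are specified is given a constant label. In this case $\cost_S(A)=|\partial_SA|$. Hence the source side of a closest minimum $(S,T)$-cut is $S$-closest.

If $h$ vanishes outside $A$, we write $\lambda h$ for the function that equals $\lambda(v)h(v)$ on $A$ and $0$ elsewhere.

\begin{lemma}\label{lem:support}
Fix $S\subseteq V$ and an $S$-closest labeled set $(A,\lambda)$. With probability at least $1-2^n/q$, there is a function $h$ with support exactly $A$ such that $h\in\cH_S$ and $\lambda h\in\cH_S$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the space of the functions $h$ that vanish outside $A$ and satisfy $h,\lambda h\in\cH_S$. Consider equation~(\ref{eq:harm}) at a vertex $v\notin S$, for $h$ and for $\lambda h$. If $v\in A$, then the second equation is $\lambda(v)$ times the first. If $v\notin A$, then the two equations together read
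\begin{equation}\label{eq:pair}
\sum_{u\in A:\,(u,v)\in E}w_{uv}\,h(u)\cdot(1,\lambda(u))=(0,0),
\end{equation}
and they impose at most $r_A(v)$ independent conditions. Therefore
\[
\dim\mathcal K\ge|A|-|A\setminus S|-\sum_{v\notin A\cup S}r_A(v)=|S|-\cost_S(A)=:d .
\]

Now fix a function $h$ whose support $A'$ is a proper subset of $A$. We bound the probability that $h\in\mathcal K$. At $v\in A'\setminus S$ we have $h(v)\ne0$, so~(\ref{eq:harm}) holds with probability at most $1/q$. At $v\notin A'\cup S$, equation~(\ref{eq:pair}) must hold. Its left side is uniformly distributed on a subspace of $\F^2$ of dimension $r_{A'}(v)$, so it vanishes with probability $q^{-r_{A'}(v)}$. The equations at different vertices involve disjoint sets of weights, and so they are independent.

There are at most $q^{|A'|}$ functions with support $A'$. The expected number of them in $\mathcal K$ is therefore at most $q^{|S|-\cost_S(A')}$, which is at most $q^{d-1}$ because $A$ is $S$-closest. Summing over $A'$, the expected number of functions in $\mathcal K$ with support different from $A$ is at most $2^nq^{d-1}$. If no function in $\mathcal K$ has support $A$, then this number is $|\mathcal K|\ge q^d$. Markov's inequality completes the proof.
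\end{proof}

A union bound over the $4^n$ pairs $(S,D)$ shows that, with high probability,
\begin{equation}\label{eq:all}
\text{for all }S\subseteq V,\text{ every unlabeled $S$-closest set $D$ is the support of some }h\in\cH_S .
\end{equation}

Let $z$ be an indeterminate. For a nonzero rational function $f\in\F(z)$, let $\ord f$ be its order of vanishing at $z=0$, and let $\ord0=\infty$. The next lemma is the usual local search for valuated matroids~\cite{DW}.

\begin{lemma}\label{lem:basis}
Given a matrix over $\F[z]$ with $d$ rows, one can compute in polynomial time a set $\mathcal B$ of at most $d$ columns with the following property. For every nonzero vector $\varphi$ in the row space over $\F(z)$, the minimum of $\ord\varphi(c)$ over all columns $c$ is attained at a column of $\mathcal B$.
\end{lemma}

\begin{proof}
Ranks and determinants over $\F[z]$ can be computed in polynomial time. Keep a maximal independent set of rows, and let $\mathcal B$ be the column set of a nonsingular submatrix that uses all these rows. While exchanging one column of $\mathcal B$ decreases the order of the determinant, make this exchange. The order is a nonnegative integer bounded by the degree of the determinant, so there are polynomially many exchanges. At the end, by Cramer's rule, every column is a linear combination of the columns in $\mathcal B$ with coefficients of nonnegative order. The entries of $\varphi$ satisfy the same linear relations.
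\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}\label{sec:cover}

Compute a basis $h_1,\dots,h_{|S|}$ of $\cH_S$. Let $\Gamma=(I-zW)^{-1}$. The polynomial $\det(I-zW)$ has constant term $1$, and $\Gamma$ is the identity matrix at $z=0$. Hence
\begin{equation}\label{eq:order}
\ord\Gamma_{vv}=0\qquad\text{and}\qquad\ord\Gamma_{yv}\ge1\quad\text{for }y\ne v .
\end{equation}
Form the matrix $\Psi$ with a row for each pair $(j,b)$, where $1\le j\le|S|$ and $b\in T$, and a column for each arc $(u,y)$. Its entries are
\[
\Psi_{(j,b),(u,y)}=h_j(u)\,\Gamma_{yb}.
\]
Multiplying $\Psi$ by $\det(I-zW)$ makes the entries polynomials of degree less than $n$ and does not change the row space. Apply Lemma~\ref{lem:basis} to obtain a set $\mathcal B$ of at most $|S||T|$ arcs. The algorithm returns the set $M$ consisting of $S$ and the heads of the arcs in $\mathcal B$.

To prove correctness, let $S'\subseteq S$ and $T'\subseteq T$. Let $C$ be the closest minimum $(S',T')$-cut, let $D$ be its source side, and put $Q=V\setminus(D\cup C)$.

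\begin{claim}\label{cl:green}
With high probability, for every $v\in C$ there is a vector $\beta\in\F(z)^V$ supported on $T'$ such that $(\Gamma\beta)(y)=\Gamma_{yv}$ for all $y\in D\cup C$.
\end{claim}

\begin{proof}
By Menger's theorem, there are $|C|$ vertex-disjoint paths from $S'$ to $T'$, and each contains exactly one vertex of $C$. After this vertex a path cannot enter $D$, because it could leave $D$ only through $C$. So we obtain disjoint paths, one starting at each vertex of $C$, such that each path meets $T'$ exactly in its last vertex and has all vertices after the first in $Q$.

Consider the submatrix of $I-zW$ with rows $(C\cup Q)\setminus T'$ and columns $Q$. To each row $u$ on one of the paths assign the column of its successor. To every other row $u$ assign the column $u$. This assignment is injective, so it selects a square submatrix. Set $z=1$, give weight $1$ to the arcs of the paths, and give weight $0$ to all other arcs. The square submatrix becomes block diagonal, with a triangular block for each path and a block $(1)$ for each other row, and its determinant is $\pm1$. Thus its determinant at $z=1$ is a nonzero polynomial of degree at most $n$ in the weights. With probability at least $1-n/q$, the rows $(C\cup Q)\setminus T'$, restricted to the columns $Q$, are therefore linearly independent over $\F(z)$.

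In that case, for each $v\in C$ there is $f\in\F(z)^V$ supported on $Q$ such that $(I-zW)f$ agrees with the unit vector $e_v$ on $(C\cup Q)\setminus T'$. The two vectors also agree on $D$. Indeed, both vanish there, as $f$ is zero on $D$ and on all out-neighbors of $D$. Hence $\beta=e_v-(I-zW)f$ is supported on $T'$. Finally, $\Gamma\beta=\Gamma e_v-f$, and $f$ vanishes on $D\cup C$.
\end{proof}

By a union bound, with high probability Claim~\ref{cl:green} holds for all pairs $(S',T')$ and~(\ref{eq:all}) holds. Assume this, and let $v\in C\setminus S$. We show that $v\in M$.

Take $h\in\cH_{S'}\subseteq\cH_S$ with support $D$, and take $\beta$ from Claim~\ref{cl:green}. The vector defined by $\varphi(u,y)=h(u)\cdot(\Gamma\beta)(y)$ lies in the row space of $\Psi$. If $h(u)\ne0$, then $u\in D$, and hence $y\in D\cup C$. Therefore
\[
\varphi(u,y)=h(u)\,\Gamma_{yv}\qquad\text{for every arc }(u,y).
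\]
By~(\ref{eq:order}), all entries of $\varphi$ have nonnegative order, and the order is $0$ exactly on the arcs from $D$ to $v$. Such an arc exists, because $v\in\partial_{S'}D\setminus S'$. By Lemma~\ref{lem:basis}, one of these arcs belongs to $\mathcal B$, and so $v\in M$. \qed

\subsection{Covering an approximate solution}\label{sec:mark}

From now on, $G$ is undirected. The first lemma finds a cheap replacement, inside a small set, for the boundary of one cluster.

\begin{lemma}\label{lem:requests}
Given $(G,\cP)$ and $Y\subseteq V$, one can compute in randomized polynomial time a set $M\supseteq Y$ of size $\Oh(|Y|^3)$ such that, with high probability, the following holds. For every $R\subseteq Y$ and every $A\subseteq V\setminus R$ that contains no request, there is $C\subseteq M$ such that
\begin{itemize}
\item[(i)] $|C|\le|N(A)\setminus R|$, and
\item[(ii)] no component of $G-(R\cup C)$ that meets $A\cap Y$ contains a request.
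\end{itemize}
\end{lemma}

\begin{proof}
Compute a basis $h_1,\dots,h_{|Y|}$ of $\cH_Y$, and put $g(u)=(h_1(u),\dots,h_{|Y|}(u))$. Order each request arbitrarily. Select a family $\cQ\subseteq\cP$ of at most $|Y|^2$ requests whose tensors $g(s)\otimes g(t)$ span the tensors of all requests. Let $T$ consist of $Y$ and the ends of the requests in $\cQ$. Let $M$ be the set given by Theorem~\ref{thm:cover} for $Y$ and $T$. Then $|M|=\Oh(|Y|^3)$. Assume that $M$ has the property stated in that theorem and that~(\ref{eq:all}) holds.

Given $R$ and $A$, put $S'=(A\cap Y)\cup R$ and $T'=T\setminus A$. The set $\partial_{S'}A=R\cup N(A)$ is an $(S',T')$-cut. Let $C^*\subseteq M$ be the closest minimum $(S',T')$-cut, and let $D$ be its source side. Since $R\subseteq S'\cap T'$, we have $R\subseteq C^*$. Thus $C=C^*\setminus R$ satisfies (i).

A component of $G-C^*$ that meets $S'$ lies inside $D$. So for (ii) it suffices to show that $D$ contains no request. Take $h\in\cH_{S'}\subseteq\cH_Y$ with support $D$. The product $h(s)h(t)$ is a linear function of $g(s)\otimes g(t)$. It vanishes for every request in $\cQ$, because $D\cap T\subseteq A$ and $A$ contains no request. Hence it vanishes for every request in $\cP$.
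\end{proof}

The second lemma deals with vertices that border several clusters. For a labeled set $A$ and a set $X\subseteq V$, a \emph{junction} is a vertex $v\notin A\cup X$ with $r_A(v)=2$.

\begin{lemma}\label{lem:junctions}
Given $G$, $X\subseteq V$, and $B$, one can compute in randomized polynomial time a set $Y\supseteq X$ with $|Y|\le|X|+B|X|^2$ and the following property. For each fixed $X$-closest labeled set $(A,\lambda)$ with $\cost_X(A)\le2B$, with high probability $Y$ contains all junctions of $A$.
\end{lemma}

\begin{proof}
Define $g(u)\in\F^{|X|}$ from a basis of $\cH_X$, as in the previous proof. For $v\in V\setminus X$, let $L_v$ be the span of the tensors $g(u)\otimes g(u')$ with $u,u'\in N(v)$. Start with $Y=X$ and perform $B$ rounds. In each round, greedily choose at most $|X|^2$ vertices outside $Y$ whose subspaces span $\sum_{v\notin Y}L_v$, and add them to $Y$.

By Lemma~\ref{lem:support}, with high probability there is $h$ with support $A$ such that $h$ and $h'=\lambda h$ both belong to $\cH_X$. Then there is a linear functional $\Phi$ with
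\[
\Phi\big(g(u)\otimes g(u')\big)=h(u)h'(u')-h'(u)h(u')\qquad\text{for all }u,u'\in V .
\]
The right side equals $h(u)h(u')(\lambda(u')-\lambda(u))$ if $u,u'\in A$, and it is zero otherwise. So it is nonzero exactly when $u$ and $u'$ are vertices of $A$ with different labels. A vertex of $A$ cannot have two such neighbors. Hence, for $v\notin X$, the functional $\Phi$ is nonzero on $L_v$ if and only if $v$ is a junction.

Suppose that a junction $v$ is never chosen. In each round, $L_v$ is contained in the sum of the chosen subspaces, so $\Phi$ is nonzero on one of them. Thus each round chooses a new junction, and $A$ has at least $B+1$ junctions. Each contributes $2$ to $\cost_X(A)\le2B$, a contradiction.
\end{proof}

We now combine the two lemmata.

\begin{lemma}\label{lem:main}
There is a randomized polynomial time algorithm that, given an instance $I=(G,\cP)$ of \VM{} and $B\ge2$, either correctly concludes that $\opt(I)>B$ or returns a set $M$ of $\Oh(B^9\log^6B)$ vertices. If $\opt(I)\le B$, then with high probability $M$ contains a multicut of size at most $2\,\opt(I)$. If we are promised that the neighborhood of every vertex is a union of two cliques, then the bound on $|M|$ improves to $\Oh(B^3\log^3B)$.
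\end{lemma}

\begin{proof}
By Lemma~\ref{lem:approx}, we either conclude that $\opt(I)>B$ or find a multicut $X$ of size $\Oh(B\log B)$. In the general case, compute $Y$ by Lemma~\ref{lem:junctions}, so that $|Y|=\Oh(B^3\log^2B)$. In the two-clique case, put $Y=X$. Return the set $M$ given by Lemma~\ref{lem:requests} for $Y$. The size bounds follow.

Let $Z$ be a minimum multicut, and suppose that $|Z|\le B$. Let $A^*$ be the union of the components of $G-Z$ that meet $X$. Note that $N(A^*)\subseteq Z$ and $X\setminus A^*=X\cap Z$.

\begin{claim}\label{cl:split}
With high probability, there are $R\subseteq Y$ and sets $A_1,\dots,A_p\subseteq V\setminus R$, none of which contains a request, such that
\[
X\subseteq R\cup A_1\cup\dots\cup A_p\qquad\text{and}\qquad|R|+\sum_{i=1}^p|N(A_i)\setminus R|\le2|Z| .
\]
\end{claim}

\begin{proof}
In the two-clique case, let $R=X\cap Z$ and let the $A_i$ be the components that form $A^*$. Each set $N(A_i)\setminus R$ lies in $Z\setminus X$, and every vertex of $Z$ is adjacent to at most two components of $G-Z$. The inequality follows.

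In the general case, label the components that form $A^*$ by distinct elements of $\F$. Then
\[
\cost_X(A^*)\le|X\cap Z|+2|Z\setminus X|\le2|Z| .
\]
Among the subsets of $A^*$ of minimum $\cost_X$, let $A$ be an inclusion-minimal one. Then $A$ is $X$-closest and $\cost_X(A)\le2|Z|\le2B$. The choice of $A$ does not depend on the random weights. So, by Lemma~\ref{lem:junctions}, with high probability the set $J$ of its junctions is contained in $Y$.

Put $R=(X\setminus A)\cup J$, and let $A_1,\dots,A_p$ be the classes of $A$ with equal labels. Each class lies in a component of $G-Z$ and therefore contains no request. A vertex $v\in N(A_i)\setminus R$ is outside $A\cup X$ and is not a junction. Hence $r_A(v)=1$, and $v$ is adjacent to no other class. We obtain
\[
|R|+\sum_{i=1}^p|N(A_i)\setminus R|=\cost_X(A)-|J|\le2|Z|. \qedhere
\]
\end{proof}

For each $i$, let $C_i\subseteq M$ be the set provided by Lemma~\ref{lem:requests} for $R$ and $A_i$. Put $Z'=R\cup C_1\cup\dots\cup C_p$. Then $Z'\subseteq M$ and $|Z'|\le2|Z|$.

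Consider a component $K$ of $G-Z'$. If $K$ avoids $X$, then it lies in a component of $G-X$ and contains no request. Otherwise $K$ contains a vertex of $X\setminus R$, and this vertex belongs to $A_i\cap Y$ for some $i$. Then $K$ lies in a component of $G-(R\cup C_i)$ that meets $A_i\cap Y$, and again $K$ contains no request. Thus $Z'$ is a multicut.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kernel}}\label{sec:proof}

We may assume that $2\le B\le N$. For $B\le1$ the parameterized problem is solvable in polynomial time, and for $B>N$ the instance is already small. In each case below, we condition on the success of Lemma~\ref{lem:main} and verify Observation~\ref{obs:lossy}.

\paragraph{Vertex Multicut.}
Apply Lemma~\ref{lem:main}. If it reports that $\opt(I)>B$, or if $M$ is not a multicut, then we reject. This is correct because a superset of a multicut is a multicut. Otherwise we output the instance $(G_M,\cP_M)$ of Lemma~\ref{lem:torso} with the budget $2B$. Its multicuts are exactly the multicuts of the input that lie in $M$, so both conditions of Observation~\ref{obs:lossy} hold.

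\paragraph{Edge Multicut and Correlation Clustering.}
We treat the two problems together. In \EM, regard all edges as positive. In \CC, there are no requests. Call a set $Z$ of edges \emph{feasible} if, in the graph formed by the positive edges outside $Z$, no component contains a request or both ends of a negative edge outside $Z$.

For \EM, the feasible sets are the multicuts. For \CC, the disagreements of any clustering form a feasible set. Conversely, for feasible $Z$, the components just described form a clustering whose disagreements all lie in $Z$. So in both problems $\opt(I)$ is the minimum size of a feasible set.

We encode feasibility by vertex deletion. Replace each positive edge $e=uv$ by a path $u,a_e,v$. Replace each negative edge $e=uv$ by a path $u,a_e,b_e$ and the request $\{b_e,v\}$. Here $a_e$ and $b_e$ are new vertices. A set $Z$ is feasible if and only if $\{a_e:e\in Z\}$ is a multicut of the new instance.

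Apply Lemma~\ref{lem:torso} to the set $U$ of all vertices $a_e$. Each $a_e$ has at most two neighbors, both outside $U$, so after the elimination its neighborhood is a union of two cliques. Lemma~\ref{lem:main} now either lets us reject or gives a set $M$ of $\Oh(B^3\log^3B)$ edges. If $\opt(I)\le B$, then $M$ contains a feasible set of size at most $2\,\opt(I)$. If $M$ is not feasible, we reject. Otherwise we construct $I'$ as follows.
\begin{itemize}
\item Contract all positive edges outside $M$. As $M$ is feasible, this does not identify the ends of a request or of a negative edge outside $M$.
\item Delete every resulting vertex that is incident with no edge of $M$, together with its requests and negative edges. Such a vertex stands for a whole component of the positive edges of the input.
\item Keep all edges of $M$ and one copy of each remaining request. For each pair of remaining vertices joined by negative edges outside $M$, replace these edges by $2B+1$ parallel negative edges.
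\end{itemize}
The instance $I'$ has at most $2|M|$ vertices and size polynomial in $B$.

A feasible set $Z\subseteq M$ yields a solution of $I'$ of cost at most $|Z|$, which gives condition (i). For condition (ii), an edge multicut of $I'$ is also a multicut of $I$. A clustering of $I'$ of cost at most $2B$ violates none of the bundles of $2B+1$ negative edges. We undo the contractions and make each deleted vertex a separate cluster. This gives a clustering of $I$ of the same cost. \qed

\section{Kernelization Lower Bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. For a digraph $H$, let $\fvs(H)$ be the minimum number of vertices whose deletion leaves $H$ acyclic. We use two known hardness results.

\begin{proposition}[\cite{KMS17,KMS23,Svensson}]\label{prop:gap}
Let $\gamma=1/\sqrt2$. For every $\delta>0$, it is $\mathsf{NP}$-hard to distinguish $n$-vertex digraphs $H$ with $\fvs(H)\le(\gamma+\delta)n$ from those with $\fvs(H)\ge(1-\delta)n$. Assuming UGC, the same holds with $\gamma=0$.
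\end{proposition}

The first statement is the gap for \textsc{Vertex Cover} that follows from the 2-to-2 theorem~\cite{KMS17,KMS23}, with every edge replaced by two opposite arcs. The second is due to Svensson~\cite{Svensson}.

The next lemma composes many digraphs into one instance of \EM. The idea of selecting an instance by the place where a long cycle is cut appears in the lower bound for exact kernels in~\cite{CKPPW}. We use a separate cycle for every vertex, so that a large gap survives.

\begin{lemma}\label{lem:compose}
Given digraphs $H_1,\dots,H_\tau$ on the vertex set $\{1,\dots,n\}$, one can construct in polynomial time an instance $I$ of \EM{} with
\[
\opt(I)=2n+\min_{1\le j\le\tau}\fvs(H_j).
\]
\end{lemma}

\begin{proof}
Let $m=n+2$ and $L=\tau m$. Call $\{(j-1)m+1,\dots,jm\}$ the $j$-th \emph{block}. The graph has a hub $r$ and, for each $v\in\{1,\dots,n\}$, a vertex $c_v$ and two paths
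\[
r=p^v_0,\ p^v_1,\ \dots,\ p^v_L=c_v\qquad\text{and}\qquad c_v=q^v_0,\ q^v_1,\ \dots,\ q^v_L=r .
\]
These two paths form the \emph{cycle of $v$}. Different cycles share only $r$. For $1\le i\le L$, let $e^v_i=p^v_{i-1}p^v_i$ and $f^v_i=q^v_{i-1}q^v_i$. The requests are:
\begin{itemize}
\item[(a)] $\{p^v_i,q^v_i\}$ for all $v$ and $0\le i\le L$;
\item[(b)] $\{p^u_{jm},q^v_{jm}\}$ for all $u,v$ and $1\le j<\tau$;
\item[(c)] $\{p^u_{i-1},q^v_i\}$ for every $j$, every arc $(u,v)$ of $H_j$, and every $i$ in the $j$-th block.
\end{itemize}

Let $Z$ be a multicut. Since $\{r,c_v\}$ is a request, $Z$ contains an edge of each of the two paths of $v$. Let $K$ be the set of those $v$ whose cycle contains exactly two edges of $Z$, say $e^v_{x_v}$ and $f^v_{y_v}$. For $v\in K$, the component of $r$ contains $p^v_i$ exactly when $i<x_v$, and it contains $q^v_i$ exactly when $i\ge y_v$. The rest of the cycle forms one other component. So the requests (a) force $x_v=y_v$.

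If $u,v\in K$ and $x_v\le jm<x_u$ for some $j$, then a request (b) is connected. Hence all $x_v$ with $v\in K$ lie in one block, say the $j$-th. If $(u,v)$ is an arc of $H_j[K]$ and $x_v\le x_u$, then the request (c) with $i=x_u$ is connected. Thus $x$ strictly increases along the arcs of $H_j[K]$, and $H_j[K]$ is acyclic. It follows that
\[
|Z|\ge2|K|+3(n-|K|)\ge2n+\fvs(H_j).
\]

Conversely, let $H_j[K]$ be acyclic. Following a topological order, choose for $v\in K$ numbers $x_v=y_v$ in $\{(j-1)m+2,\dots,jm-1\}$ that strictly increase along the arcs of $H_j[K]$. For $v\in K$, delete $e^v_{x_v}$ and $f^v_{y_v}$. For $v\notin K$, put $x_v=1$ and $y_v=L$, and delete $e^v_1$, $e^v_L$, and $f^v_L$. In total we delete $2n+(n-|K|)$ edges.

Every request has the form $\{p^u_i,q^v_{i'}\}$ with $i'\ge i$. A component that avoids $r$ lies on one cycle. If it contains both $p^v_i$ and $q^v_{i'}$, then $i>i'$. So such a component contains no request.

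The component of $r$ contains $\{p^u_i,q^v_{i'}\}$ exactly when $i<x_u$ and $y_v\le i'$. For a request of any of the three types, this implies $y_v\le x_u$. As $x_u\le L-1$ and $y_v\ge2$ for all $u$ and $v$, we then have $u,v\in K$. A request (a) would need $y_v<x_v$, which is false. A request (b) would need $x_v$ and $x_u$ to lie in different blocks, which is also false. A request (c) would need $x_v\le i\le x_u$. Then $i$ lies in the $j$-th block, so $(u,v)$ is an arc of $H_j[K]$ and $x_u<x_v$, a contradiction. Hence the deleted edges form a multicut.
\end{proof}

The rest of the argument is the covering method of Fortnow and Santhanam~\cite{FS}, in the interactive form used in~\cite{DvM,LPRS}. We include it to show that randomized kernels are covered.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The optimum in Lemma~\ref{lem:compose} is at most $3n$, and we use the budget $B=3n$. The lemma also holds for the other two problems. For \CC, make all edges positive and replace each request by $3n+1$ parallel negative edges. For \VM, subdivide all edges and apply Lemma~\ref{lem:torso} to the subdivision vertices. Neither step changes the optimum.

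Let $\gamma$ be as in Proposition~\ref{prop:gap} and let $\alpha<3/(2+\gamma)$. Suppose that one of the problems has an $\alpha$-approximate kernel whose output has at most $B^c$ bits, for an integer $c$. If the kernel is randomized, then for each input length $N$ some choice of the random bits works for all of the at most $2^N$ inputs. We give these bits as advice and treat the kernel as deterministic.

Choose $\delta>0$ with $\alpha(2+\gamma+\delta)<3-2\delta$. Proposition~\ref{prop:gap} maps each Boolean formula of length $\ell$ to a digraph. By taking disjoint copies and adding isolated vertices, we may assume that all these digraphs have the same number $n=\ell^{\Oh(1)}$ of vertices. We may also assume that $\fvs\le(\gamma+\delta)n$ for satisfiable formulas and $\fvs\ge(1-2\delta)n$ for unsatisfiable ones.

Put $\tau=(3n)^c+1$. Given a $\tau$-tuple of formulas of length $\ell$, compose their digraphs by Lemma~\ref{lem:compose} and apply the reduction algorithm. Call the result the \emph{image} of the tuple. There are at most $2^\tau$ images. For each image $y$, fix an optimal solution $\sigma_y$. Given a tuple with image $y$ and the solution $\sigma_y$, the lifting algorithm returns an $\alpha$-approximate solution of the composed instance. The value of this solution is at least $(3-2\delta)n$ if all the formulas are unsatisfiable. Otherwise it is at most $\alpha(2+\gamma+\delta)n<(3-2\delta)n$.

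Let $\mathcal U$ be a nonempty set of unsatisfiable formulas of length $\ell$. Some $y$ is the image of at least $(|\mathcal U|/2)^\tau$ tuples from $\mathcal U^\tau$, and these tuples involve at least half of $\mathcal U$. Start with all unsatisfiable formulas of length $\ell$, remove such a half, and repeat. We obtain a list of at most $\ell+1$ images such that every unsatisfiable formula of length $\ell$ occurs in a tuple of unsatisfiable formulas whose image is on the list.

Give the list and the solutions $\sigma_y$ as advice. To certify that a formula is unsatisfiable, guess a tuple that contains it and check that its image $y$ is on the list. Then lift $\sigma_y$ and check that the value is at least $(3-2\delta)n$. By the two preceding paragraphs, some guess succeeds if and only if the formula is unsatisfiable. Thus $\mathsf{coNP}\subseteq\mathsf{NP}/\mathsf{poly}$, which is equivalent to $\collapse$. The values $\gamma=1/\sqrt2$ and $\gamma=0$ give the two statements.
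\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that lossy kernelization achieves a constant ratio for \CC, \EM, and \VM, although exact kernelization and constant-factor approximation are both believed to be impossible for them. Assuming UGC and $\mathsf{NP}\not\subseteq\mathsf{coNP}/\mathsf{poly}$, the best possible ratio lies between $3/2$ and $2$. Determining it is the main open question, and the edge and vertex versions may have different answers.

Our kernels are randomized, and it would be interesting to obtain Theorems~\ref{thm:kernel} and~\ref{thm:cover} deterministically. We have not tried to optimize the size of the kernel for \VM. Finally, our clusters have no size constraints, in contrast to those of~\cite{BFGPS}. Pushing a cut towards the terminals changes the sizes of the clusters, so our method does not apply to the constrained setting. Which size constraints still allow a constant-ratio kernel for \CC?

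\end{document}
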